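# Hénon maps without critical points: the full dissipative range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a dissipative complex Hénon map with no critical point, in the sense of Pujals–Rodriguez Hertz and Valenzuela-Henríquez, in the closure $J^*$ of its saddles. We prove that $J=J^*$, that the interior of $K^+$ consists of finitely many attracting and parabolic basins, and that $f$ is hyperbolic unless it has a semi-parabolic cycle. These conclusions were known for $|\operatorname{Jac}f|<(\deg f)^{-2}$. We prove them for all $|\operatorname{Jac}f|<1$.

## 1. Introduction

A *Hénon map* $f$ is a finite composition of maps $(z,w)\mapsto(w,p(w)-\delta z)$ with $\deg p\ge2$ and $\delta\ne0$. Let $d$ be its degree and $b=|\operatorname{Jac}f|$. Let $K^\pm$ be the sets of points with bounded forward, respectively backward, orbit. Put
$$K=K^+\cap K^-,\qquad J^\pm=\partial K^\pm,\qquad J=J^+\cap J^-,\qquad \mathcal U=\operatorname{Int}K^+.$$
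Let $J^*\subset J$ be the closure of the set of saddle periodic points. The map is *hyperbolic* if $J$ is a hyperbolic set. A periodic point is *semi-parabolic* if one multiplier is a root of unity and the other has modulus less than $1$.

A compact invariant set has a *dominated splitting* if it carries invariant complex line fields $E^s\oplus E^c$ with
$$\|Df^n|E^s(x)\|\le C\theta^n\|Df^n|E^c(x)\|\qquad(n\ge0)$$
for some $C$ and some $\theta<1$. Such a splitting is continuous.

Suppose $b<1$. Call $\beta=(\beta_-,\beta_+)$ *admissible* if $b<\beta_+\le\beta_-\le1$. The projective action of $Df^n$ has derivative of norm $b^n/|Df^nv|^2$ at a unit vector $v$. The critical set $\operatorname{Crit}(\beta)$ of [V] is therefore the set of $x\in J$ carrying a unit vector $v$ such that
$$|Df^n(x)v|^2\le(b/\beta_+)^n,\qquad |Df^{-n}(x)v|^2\le(\beta_-/b)^n\qquad(n\ge0).\tag{1}$$

### Previous results

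* Valenzuela-Henríquez [V], following Pujals and Rodriguez Hertz [PRH], showed that $J$ has a dominated splitting if and only if $\operatorname{Crit}(\beta)=\emptyset$ for all $b<\beta_+\le\beta_-<1$. Crovisier and Pujals [CP] give a criterion for real surfaces corresponding to $\beta=(1,1)$.
* Lyubich and Peters [LP] assume domination on $J$ **and $b<d^{-2}$**. They prove that $J=J^*$, that $\mathcal U$ consists of finitely many attracting and parabolic basins, and that $f$ is hyperbolic if it has no semi-parabolic cycle.
* Guerini and Peters [GP] deduce $J=J^*$ from domination on $J^*$, again **for $b<d^{-2}$**.
* For arbitrary $b$, Dujardin [D] deduces $J=J^*$ from **uniform hyperbolicity** on $J^*$. For $b\le1$, Bedford and Dujardin [BD] deduce hyperbolicity from domination on $J^*$ **together with a uniform size of the local unstable manifolds** of saddles.

### The new result

**Theorem.** *Let $f$ be any Hénon map with $b<1$. The following are equivalent.*

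1. *$\operatorname{Crit}(\beta)\cap J^*=\emptyset$ for one admissible $\beta$.*
2. *$\operatorname{Crit}(\beta)=\emptyset$ for every admissible $\beta$.*
3. *$J^*$ has a dominated splitting.*
4. *$J$ has a dominated splitting.*

*If these conditions hold, then:*

**(A)** *$J=J^*$.*

**(B)** *$\mathcal U$ has finitely many components, and each is a component of the basin of an attracting or semi-parabolic cycle. In particular there are no wandering components and no rotation domains.*

**(C)** *The set $T$ of semi-parabolic points is finite. Every ergodic measure on $J$ not carried by $T$ has a positive Lyapunov exponent. The map $f$ is hyperbolic if and only if $T=\emptyset$.*

The implications $1\Rightarrow4$ and $3\Rightarrow4$ and the conclusions (A)–(C) are new for $d^{-2}\le b<1$. In particular, a dissipative Hénon map is hyperbolic exactly when it has no critical point in $J^*$ and no semi-parabolic cycle. This is a counterpart, for all dissipative Hénon maps, of the Pujals–Sambarino theorem [PS], whose absence in the complex setting is noted in [V].

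**Corollary.** *For every Hénon map, whatever its Jacobian, a dominated splitting on $J^*$ implies $J=J^*$.*

Indeed, for $b>1$ apply the Theorem to $f^{-1}$. For $b=1$, domination implies hyperbolicity on $J^*$, and [D] applies.

### Method

In [LP] and [GP], the bound $b<d^{-2}$ allows the use of Wiman's theorem, which bounds the degree of stable manifolds in a large bidisk. We use no such degree bound. There are two new ingredients.

The first (§4) shows that no strong stable leaf contains a disc lying in $K$. Such a disc would force the backward Green function to be exponentially small on a set whose volume decays at an arbitrarily small exponential rate. This contradicts dissipation. The reduction of $J=J^*$ to the absence of such discs follows the strategy of [F], [GP] and [D].

The second (§§5–6) is a lower bound for $\|Df^m\|$ by the distance to a finite-time "postcritical set", combined with an extremal argument against wandering components. As in [LP], the model is Mañé's work on inverse branches [M].

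## 2. Background

From now on $b<1$. We write $D_r=\{|\zeta|<r\}$ and $\mathbb D=D_1$. The letter $C$ denotes constants that may change from line to line. We use the following known facts.

**(F1)** [BS1, FS] The Green functions $G^\pm\ge0$ are plurisubharmonic and locally Hölder continuous. They vanish exactly on $K^\pm$, are pluriharmonic elsewhere, and satisfy $G^\pm\circ f=d^{\pm1}G^\pm$. The function $\max(G^+,G^-)$ is proper. Thus forward orbits of compact subsets of $K^+$ are bounded and accumulate only on $K$. Also $K^-=J^-$, so $K\setminus\mathcal U=J$.

**(F2)** [FM] Each iterate of $f$ has finitely many fixed points.

**(F3)** For a saddle $p$, the manifold $W^s(p)$ is a dense subset of $J^+$ [BS2]. The boundary of $W^s(p)\cap K^-$ in the intrinsic topology of $W^s(p)$ lies in $J^*$ [DL, Lemma 5.1].

**(F4)** [BS2] Let $U$ be an invariant component of $\mathcal U$ in which some orbit has a limit point. Then either $U$ is an attracting basin, or it is a *rotation domain*. In the second case $U$ contains a properly embedded invariant disc or annulus $\Sigma$, on which $f$ is conjugate to an irrational rotation, and every orbit in $U$ is asymptotic to an orbit in $\Sigma$.

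**(F5)** [U, H; see also RT, §3] At a semi-parabolic point, a suitable iterate has the following form in local holomorphic coordinates:
$$F(s,t)=\big(s-s^{k+1}+O(s^{k+2}),\ \nu t+O(|s|^2+|t|^2)\big),\qquad k\ge1,\quad|\nu|<1.$$
The first error term is uniform in $t$. The order $k$ is finite by (F2).

If the splitting on a compact invariant set is dominated, the angle between $E^s$ and $E^c$ is bounded below. Hence on that set
$$\|Df^n\|\le C_0\|Df^n|E^c\|,\qquad\|Df^n|E^s\|^2\le C(\theta b)^n.\tag{2}$$

**Lemma 2.1.**
(a) *Every $f^k$-invariant probability measure $\mu$ on $J$ satisfies $\int\log\|Df^k\|\,d\mu\ge0$.*

(b) *If a compact invariant set $X\subset J$ has a dominated splitting, then for every $\varepsilon>0$ there is $c_\varepsilon>0$ such that $\|Df^n|E^c\|\ge c_\varepsilon e^{-\varepsilon n}$ on $X$ for all $n\ge0$.*

*Proof.* (a) Otherwise Birkhoff's theorem gives $x\in J$, $\lambda<1$ and $C\ge1$ with $\prod_{i<n}\|Df^k(f^{ik}x)\|\le C\lambda^n$ for all $n$. Choose $r>0$ such that $\|Df^k(z)\|\le\lambda^{-1}\|Df^k(y)\|$ whenever $y\in J$ and $|z-y|\le r$. By induction, $f^{kn}B(x,r/C)\subset B(f^{kn}x,r)$ for all $n$. So $x\in\mathcal U$, a contradiction.

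(b) Fix $k$ with $C_0<e^{\varepsilon k}$. If (b) fails, there are arbitrarily long $f^k$-orbit segments on which the average of $\log\|Df^k|E^c\|$ is at most $-\varepsilon k$. By (2), a limit of their empirical measures contradicts (a). ∎

## 3. Critical points and domination

The next proposition is a version of the criteria in [PRH, V, CP]. We give a short proof, based on the classical bounded-orbit argument of Sacker–Sell, Selgrade and Mañé.

**Proposition 3.1.** *Let $X\subset J$ be compact and invariant, and let $\beta$ be admissible. Then $X$ has a dominated splitting if and only if $X\cap\operatorname{Crit}(\beta)=\emptyset$.*

*Proof.* Suppose $X$ has a dominated splitting. A vector outside $E^s$ violates the first inequality in (1), by Lemma 2.1(b). A vector in $E^s$ violates the second, by (2).

Conversely, suppose $X\cap\operatorname{Crit}(\beta)=\emptyset$. Put $A^n=(\beta_+/b)^{n/2}Df^n$ for $n\in\mathbb Z$. No vector $v\neq0$ over $X$ has a bounded two-sided $A$-orbit. Otherwise, choose $n_i$ with $|A^{n_i}v|\to\sup_n|A^nv|$. A limit of the normalized vectors $A^{n_i}v$ would satisfy (1).

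By compactness there is $n_0$ with $\max_{|n|\le n_0}|A^nv|\ge2|v|$ for all $v$. Start at an index $j\in[0,n]$ and repeatedly move by at most $n_0$ so as to double the norm, until the index is within $n_0$ of an endpoint. This gives
$$|A^jv|\le C\,2^{-\min(j,n-j)/n_0}\max(|v|,|A^nv|)\qquad(0\le j\le n).\tag{3}$$

Let $E^s(x)$ and $E^c(x)$ be the spaces of vectors with bounded forward, respectively backward, $A$-orbit. They are invariant and intersect trivially. By (3), they are contracted exponentially and uniformly by $A$ and $A^{-1}$ respectively. It remains to show that both are nonzero.

Since $|\det A|=\beta_+\le1$, there are unit vectors $v_n$ at $x$ with $|A^nv_n|\le1$. By (3), any limit of them lies in $E^s(x)$.

The same argument gives $E^c(x)\ne0$, unless $\|A^n(f^{-n}x)\|\le1$ for all large $n$. In that case (3) gives $\|Df^k\|\le\|A^k\|\le C2^{-k/n_0}$ on the $\alpha$-limit set of $x$, for every $k$. This contradicts Lemma 2.1(a). ∎

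## 4. Domination on $J^*$ implies $J=J^*$

**In the rest of the paper, $J^*$ has a dominated splitting.** Statements (A)–(C) are unchanged when $f$ is replaced by an iterate, and we do so freely.

By (2), $E^s$ is uniformly contracted. The strong stable manifold theorem [HPS] gives injectively immersed holomorphic curves $W(x)$, for $x\in J^*$, tangent to $E^s(x)$ at $x$. They are pairwise disjoint or equal, and $fW(x)=W(fx)$. For a saddle $p$ we have $W(p)=W^s(p)$.

For some $r_0>0$, a neighbourhood of $x$ in $W(x)$ is parametrized by
$$\psi(\zeta)=x+\zeta e+\varphi(\zeta)e^\perp,\qquad\zeta\in D_{2r_0},\qquad \varphi(0)=\varphi'(0)=0,\quad|\varphi'|\le1.$$
Here $(e,e^\perp)$ is an orthonormal basis with $e\in E^s(x)$. These *stable discs* depend continuously on $(x,e)$, so they form a compact family.

**Lemma 4.1.** *Every stable disc $\psi$ lies in $J^+$. If $G^-\circ\psi$ is not harmonic in any neighbourhood of $\zeta$, then $\psi(\zeta)\in J^*$.*

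*Proof.* For discs centred at saddles, this follows from (F1) and (F3). Every stable disc is a limit of such discs, and a locally uniform limit of harmonic functions is harmonic. ∎

Points of $J^*$ need not have unstable manifolds. The following discs replace them.

**Lemma 4.2.** *Fix $\varepsilon>0$. For $y\in J^*$ and $v\in E^c(y)$ with $|v|\le e^{-\varepsilon n}$, put*
$$\Gamma_{n,y}(v)=f^n\big(f^{-n}y+Df^{-n}(y)v\big).$$
*As $n\to\infty$, uniformly in $y$ and $v$,*
$$|\Gamma_{n,y}(v)-y-v|\le o(1)|v|,\qquad G^-(\Gamma_{n,y}(v))\le Cd^{-n}.$$

*Proof.* Assume $v\neq0$. For $0\le j\le n$ put $y_j=f^{j-n}y$, $v_j=Df^{j-n}(y)v$ and $z_j=f^j(y_0+v_0)-y_j$. Lemma 2.1(b) gives $|v_j|\le Ce^{-\varepsilon n/2}$. In particular $y_0+v_0$ stays bounded, which proves the second estimate.

We have $z_{j+1}=Df(y_j)z_j+O(|z_j|^2)$. By (2), $\|Df^{j-i-1}(y_{i+1})\|\le C|v_j|/|v_i|$ for $i<j$. So if $|z_i|\le2|v_i|$ for all $i<j$, then
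$$|z_j-v_j|\le C|v_j|\sum_{i<j}|v_i|\le Cne^{-\varepsilon n/2}|v_j|.$$
For large $n$ this closes an induction on $j$. The case $j=n$ is the first estimate. ∎

**Proposition 4.3.** *For every stable disc $\psi$, the function $u=G^-\circ\psi$ does not vanish on any nonempty open set.*

*Proof.* Suppose that $\Omega=\operatorname{Int}\{u=0\}\subset D_{2r_0}$ is nonempty.

*Step 1: set-up.* We have $0\notin\Omega$. Otherwise $\psi$ would map a neighbourhood of $0$ into $K$, and Cauchy's estimate would bound $\|Df^{-n}|E^s(\psi(0))\|$. Hence $\Omega$ has boundary points in $D_{2r_0}$.

At each such point $u$ vanishes, but does not vanish identically nearby. By the minimum principle, $u$ is not harmonic near that point. By Lemma 4.1, $\psi$ maps all these boundary points into $J^*$.

Choose a point where $u>0$ very close to one of them, and translate $\zeta$ so that the chosen point is the origin. We obtain $R>0$ such that $\psi$ is defined near $\overline D_{2R}$ and
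$$0<r:=\operatorname{dist}(0,\Omega)<R/2.$$
Put $O=\Omega\cap D_R$ and $Z=\partial O\cap\partial\Omega$. Points of $\partial O\setminus Z$ have modulus $R$. We use the volume-preserving holomorphic coordinates
$$\Phi(\zeta,w)=\psi(\zeta)+we^\perp.$$

Let $\alpha$ be a Hölder exponent of $G^-$ near $K$, and put $\vartheta=\max(d^{-1},2^{-\alpha})<1$. Fix $\varepsilon>0$ and a closed disc $B\subset O\cap D_{re^\varepsilon}$. For $0<|t|\le e^{-2\varepsilon n}$ define
$$\omega_t(\zeta)=t(r/\zeta)^n,\qquad u_t(\zeta)=G^-\big(\Phi(\zeta,\omega_t(\zeta))\big).$$
The function $u_t$ is subharmonic near $\{0<|\zeta|\le2R\}$. We shall prove that for large $n$, uniformly in $t$,
$$u_t\le C\vartheta^n\quad\text{on }B.\tag{4}$$

*Step 2: moving the boundary of $O$.* For $q\in Z$, let $v_q\in E^c(\psi(q))$ be the vector with $dw(v_q)=1$. It exists and depends continuously on $q$, because $\psi'(q)$ spans $E^s(\psi(q))$. By Lemma 4.2, for large $n$ and $|s|\le3|t|$ we can write
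$$\Gamma_{n,\psi(q)}(sv_q)=\Phi\big(q+\chi_q(s),\,w_q(s)\big),\qquad|\chi_q(s)|\le C_1|s|,\quad|w_q(s)-s|\le|s|/10.$$
The functions $\chi_q$ and $w_q$ are holomorphic in $s$ and continuous in $(q,s)$. Since $n|t|\to0$, for large $n$ we also have
$$|\omega_t(\zeta)|\le2|t|(r/|q|)^n\qquad\text{if }q\in\partial O\text{ and }|\zeta-q|\le3C_1|t|.\tag{5}$$

By Rouché's theorem, the equation $w_q(s)=\omega_t(q+\chi_q(s))$ has exactly one solution $s(q)$ in $|s|<3|t|$. It depends continuously on $q$, and (5) gives $|s(q)|\le3|t|(r/|q|)^n$. Put $h(q)=q+\chi_q(s(q))$. Then
$$|h(q)-q|\le3C_1|t|(r/|q|)^n.\tag{6}$$
Apply Tietze's theorem to $(h(q)-q)(|q|/r)^n$, which takes values in a closed disc. This extends $h$ continuously to $\partial O$ so that (6) still holds.

If $q\in Z$, Lemma 4.2 gives $u_t(h(q))\le Cd^{-n}$. If $q\in\partial O\setminus Z$, then $r/|q|<1/2$. By (5) and (6), the point $\Phi(h(q),\omega_t(h(q)))$ is then within $C2^{-n}$ of $\psi(q)\in K$, so $u_t(h(q))\le C2^{-\alpha n}$. Thus
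$$u_t\le C\vartheta^n\quad\text{on }h(\partial O).$$

*Step 3: the maximum principle.* Recall Eilenberg's criterion. A compact set in $\mathbb C$ separates two points $\zeta_1,\zeta_2$ of its complement in the sphere if and only if $(\zeta-\zeta_1)/(\zeta-\zeta_2)$ has no continuous logarithm on it. For $\zeta_2=\infty$ one uses $\zeta-\zeta_1$.

Let $\zeta_*\in B$. The set $\partial O$ separates $\zeta_*$ from $0$ and from $\infty$. For large $n$, uniformly in $\zeta_*$ and $t$, the straight homotopy from the identity of $\partial O$ to $h$ avoids $\zeta_*$ and $0$. The existence of a continuous logarithm is a homotopy invariant. So $h(\partial O)$ also separates $\zeta_*$ from $0$ and from $\infty$.

The component of $\mathbb C\setminus h(\partial O)$ containing $\zeta_*$ therefore lies in $\{r/2\le|\zeta|\le2R\}$. The maximum principle on this component proves (4).

*Step 4: volume.* Every point of $B\times\{0<|w|\le e^{-3\varepsilon n}\}$ lies on the graph of some $\omega_t$. By (4), for large $n$,
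$$\operatorname{vol}\{G^+\le1,\ G^-\le C\vartheta^n\}\ge\pi\operatorname{area}(B)\,e^{-6\varepsilon n}.$$
On the other hand, $\{G^+\le1,\ G^-\le d^{-k}\}$ is contained in $f^k\{G^+\le1,\ G^-\le1\}$, which has volume $Cb^{2k}$. So the left side is at most $C\vartheta^{\ell n}$, where
$$\ell=2\log(1/b)/\log d>0.$$
Neither $\vartheta$ nor $\ell$ depends on $\varepsilon$. Taking $6\varepsilon<\ell\log(1/\vartheta)$ gives a contradiction. ∎

For $0<r\le r_0$, let $\mathcal L_r$ be the union of the sets $\psi(\overline D_r)$ over all stable discs. It is compact.

**Proposition 4.4.** *For every $r\in(0,r_0]$ there is $\eta_r>0$ such that $J^+\cap\{G^-<\eta_r\}\subset\mathcal L_r$. Consequently $J=J^*$.*

*Proof.* Given $0<\delta<r_0$, there is $\eta>0$ with the following property: if $|\zeta|\le r_0$ and $G^-(\psi(\zeta))<\eta$, then $\psi(\zeta+D_\delta)$ meets $J^*$. Otherwise Lemma 4.1 and compactness would give a stable disc for which $G^-\circ\psi$ is harmonic on some disc and vanishes at its centre. It would vanish on that whole disc, contrary to Proposition 4.3.

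Thus a point $z\in\mathcal L_r$ with $G^-(z)<\eta$ is at leafwise distance at most $2\delta$ from $J^*$. Then $f^{-1}z$ is at leafwise distance at most $C\delta$ from $J^*$. Choosing $\delta$ with $C\delta\le r$, we get
$$z\in\mathcal L_r,\quad G^-(z)<\eta\quad\Longrightarrow\quad f^{-1}z\in\mathcal L_r.$$

Let $p$ be a saddle and let $z\in W^s(p)$ satisfy $G^-(z)<\eta$. Then $G^-(f^nz)<\eta$ for all $n\ge0$, and $f^nz\in\mathcal L_r$ for large $n$. Downward induction gives $z\in\mathcal L_r$. Since $W^s(p)$ is dense in $J^+$, the first assertion follows. Finally, $J\subset\bigcap_r\mathcal L_r=J^*$. ∎

This proves (A). Together with Proposition 3.1, it also proves the equivalence of conditions 1–4.

## 5. A lower bound for the derivative

### Horizontal vectors

Extend $E^s$ and $E^c$ to continuous transverse line fields near $J$. Let $e_z$ be a unit vector in $E^c(z)$, and let $\pi_z$ be a linear form of norm one with kernel $E^s(z)$. Put
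$$\mathcal C^\alpha_z=\{v^s+v^c\in E^s(z)\oplus E^c(z):\ |v^s|\le\alpha|v^c|\}.$$
After passing to an iterate, there is a compact neighbourhood $N$ of $J$ such that $Df(\mathcal C^2_z)\subset\mathcal C^1_{fz}$ whenever $z,fz\in N$. Nonzero vectors of $\mathcal C^1_z$ are called *horizontal*.

There is $c\in(0,1)$ such that
$$|Df^m(z)v|\ge c\,\|Df^m(z)\|\qquad\text{if }z,\dots,f^mz\in N\text{ and }v\text{ is a horizontal unit vector}.\tag{7}$$
To see this, choose a uniform $t_0\in(0,1)$ such that $v+tw\in\mathcal C_z^2$ for all unit vectors $w$ and all complex $|t|\le t_0$. The form $\Lambda=\pi_{f^mz}\circ Df^m(z)$ does not vanish at these vectors, so $t_0|\Lambda w|\le|\Lambda v|$. Hence
$$|Df^m(v+t_0w)|\le C|\Lambda(v+t_0w)|\le2C|Df^mv|,$$
and (7) follows.

Choose $r_1\le r_0$ so that $\mathcal L_{r_1}\subset\operatorname{Int}N$ and no tangent vector of a disc $\psi(\overline D_{r_1})$ is horizontal. By Proposition 4.4 we can fix $\eta>0$ such that
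$$Y:=J^+\cap\{G^-\le d\eta\}\subset\mathcal L_{r_1}.$$
The set $Y$ is compact and contains $J$. Put $V=\{G^-\le\eta\}$.

**Lemma 5.1.** *A germ of holomorphic curve with a horizontal tangent at a point of $Y$ is not contained in $K^+$.*

*Proof.* The curve crosses a stable disc transversally. So it crosses the stable manifold of some saddle transversally, arbitrarily near the given point. Its tangent vector there has unbounded forward iterates. By Cauchy's estimate this is impossible for a curve in $K^+$. ∎

Decreasing $c$ if necessary, fix $\rho\in(0,1)$ with the following properties.

* **(N1)** The closed $2\rho$-neighbourhood of $Y$ lies in $N$.
* **(N2)** If $z,z'\in N$ and $|z-z'|\le\rho$, then $e_z$ is horizontal at $z'$, and $|\pi_zv|\ge c|v|$ for every $v$ horizontal at $z'$.
* **(N3)** If $z\in V$, $G^+(z)\le1$ and $|z-z'|\le\rho$, then $G^-(z')<d\eta$.

Let $L\ge1$ bound $\|(Df)^{-1}\|$ on $N$, and put
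$$a=\frac{c^2\rho}{8L}.$$

### The postcritical sets

We can choose $\sigma\in(0,\rho]$, $g_0\in(0,1]$ and a compact set $Q\subset\mathcal U$ such that $S=Q\cup\{G^+\ge g_0\}$ satisfies:

* **(S1)** If $\operatorname{dist}(z,Y)<\sigma$, then the disc $z+D_{a/4}\,e_z$ meets $S$.
* **(S2)** If $G^-(z)\le d\eta$ and $z\notin S$, then $\operatorname{dist}(z,Y)<\sigma$.

Indeed, (S1) holds for small $\sigma$ and $g_0$, by Lemma 5.1 and compactness. The set
$$K^+\cap\{G^-\le d\eta\}\cap\{\operatorname{dist}(\cdot,Y)\ge\sigma\}$$
is a compact subset of $\mathcal U$. Let $Q$ be a compact neighbourhood of it in $\mathcal U$. Then (S2) holds after decreasing $g_0$. Both properties persist if $Q$ is enlarged.

Define
$$P_m=\bigcup_{k=0}^mf^k(S)=\{G^+\ge g_0\}\cup\bigcup_{k=0}^mf^k(Q),\qquad R_m(z)=\min\{\rho,\operatorname{dist}(f^mz,P_m)\}.$$

**Proposition 5.2.** *Let $z\in V$, $m\ge0$ and $y=f^mz$.*

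(a) *$\|Df^m(z)\|\ge R_m(z)$.*

(b) *If $m\ge1$ and $0<R\le R_m(z)$, there is an injective holomorphic map $\gamma:\mathbb D\to z+D_\rho\,e_z$ with $\gamma(0)=z$ and*
$$\pi_y\big(f^m\gamma(\xi)-y\big)=aR\,\xi,\qquad|f^m\gamma(\xi)-y|\le R/2.$$

We call $\gamma$ the *disc of $(z,m,R)$*. Its image under $f^m$ misses $P_m$, so $\gamma(\mathbb D)$ misses $S$. Moreover,
$$G^+\circ\gamma\le d^{-m},\qquad|\gamma'(0)|\ge aR/\|Df^m(z)\|.\tag{8}$$

*Proof.* Statement (a) is trivial for $m=0$. Assume (a) for $m-1$ and all points of $V$. We prove (b) and then (a) for $m$.

Since $R_m(z)>0$, we have $z\notin S$. Let $E$ be the compact set of those $\zeta\in\overline D_\rho$ for which $z'=z+\zeta e_z$ satisfies $|f^mz'-y|\le R/2$. For such $z'$ we have $f^mz'\notin P_m$, so $z',\dots,f^mz'$ all avoid $S$. By (N3), (S2) and (N1), they all lie in $N$.

Also $fz'\in V$ and $R_{m-1}(fz')\ge R/2$. The induction hypothesis gives $\|Df^m(z')\|\ge R/(2L)$.

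Put $H(\zeta)=\pi_y(f^m(z+\zeta e_z)-y)$. By (7) and (N2), on $E$ we have
$$|H'(\zeta)|\ge c\,|Df^m(z')e_z|\ge\frac{c^2R}{2L}.$$
Let $\tau$ be the inverse branch of $H$ with $\tau(0)=0$. Suppose it is defined on $D_t$, with values in $E$, for some $t\le aR$. Integrating the last inequalities along radii gives
$$|\tau(w)|\le\frac{2Lt}{c^2R}\le\frac\rho4,\qquad|f^m(z+\tau(w)e_z)-y|\le\frac tc\le\frac R4.$$
Since $\tau$ is Lipschitz, it extends to $\overline D_t$. Its values lie in the interior of $E$, where $H'\ne0$. So it extends to a larger disc, still with values in $E$. It follows that $\tau$ is defined on $D_{aR}$ and satisfies these bounds there. The map $\gamma(\xi)=z+\tau(aR\xi)e_z$ proves (b).

If (a) failed for $m$, take $R=R_m(z)>\|Df^m(z)\|$. By (8), $|\gamma'(0)|>a$. By Koebe's one-quarter theorem, $\gamma(\mathbb D)$ contains $z+D_{a/4}\,e_z$. This disc meets $S$ by (S2) and (S1), a contradiction. ∎

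**Lemma 5.3.** *Let $\gamma_i$ be the disc of $(z_i,m_i,R_i)$, where $z_i\to z$ and $m_i\to\infty$. Let $\gamma$ be a subsequential limit of the $\gamma_i$. If $z\in J^+$, then $\gamma$ is constant. If $z\in\mathcal U$, then $\gamma(\mathbb D)$ lies in the component of $\mathcal U$ containing $z$.*

*Proof.* By (8), $\gamma(\mathbb D)\subset K^+$. If $\gamma$ is nonconstant, its image is open in the line $z+\mathbb Ce_z$. By (N1)–(N3), any point of $J^+$ in this image lies in $Y$, and the line is horizontal there. This contradicts Lemma 5.1. So $\gamma$ is constant or avoids $J^+$, which gives both assertions. ∎

### Moving towards $J^+$

Write $\kappa(y)=\operatorname{dist}(y,J^+)$.

**Lemma 5.4.** *There is $\rho_1\in(0,\rho]$ with the following property. Let $\gamma$ be the disc of $(z,m,R)$ and let $y=f^mz$. Suppose $\operatorname{dist}(y,J)\le\rho_1$ and $\kappa(y)\le R\le\rho_1$. Then for some $|\xi|\le1/2$,*
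$$\kappa(f^m\gamma(\xi))\le\max\{0,\ \kappa(y)-aR/4\}.$$

*Proof.* Use unitary coordinates $(t,w)$ centred at $y$, with $w=\pi_y(\cdot-y)$. Let $x=(t_0,w_0)$ be a point of $J^+$ nearest to $y$.

By Proposition 4.4, $x\in\mathcal L_r$, where $r\to0$ as $\rho_1\to0$. The stable discs form a compact family and $E^s$ is continuous. So if $\rho_1$ is small, $J^+$ contains a holomorphic graph $w=\varphi(t)$ through $x$, defined for $|t|\le\rho_1$, with $|\varphi'|\le a/20$.

Write $f^m\gamma(\xi)=(t(\xi),aR\xi)$ and put $\Delta(\xi)=aR\xi-\varphi(t(\xi))$. Since $|t(\xi)-t_0|\le2R$,
$$\kappa(f^m\gamma(\xi))\le|\Delta(\xi)|,\qquad|\Delta(\xi)-(aR\xi-w_0)|\le aR/10.$$
If $|w_0|<\frac25aR$, Rouché's theorem gives a zero of $\Delta$ in $D_{1/2}$. Otherwise take $\xi=\frac25w_0/|w_0|$. Then $|\Delta(\xi)|\le|w_0|-\frac3{10}aR$, and $|w_0|\le\kappa(y)$. ∎

**Corollary 5.5.** *Let $z_i\in V$, $z_i\to z\in\mathcal U$ and $m_i\to\infty$. Suppose $y_i=f^{m_i}z_i$ satisfies $\operatorname{dist}(y_i,J)\le\rho_1$. Then for large $i$,*
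$$\kappa(y_i)\ge\tfrac a4\min\{\rho_1,\operatorname{dist}(y_i,P_{m_i})\}.$$

*Proof.* Otherwise apply Lemma 5.4 along a subsequence, with $R$ equal to this minimum. It gives $|\xi_i|\le1/2$ with $\gamma_i(\xi_i)\in J^+$. A limit disc then meets $J^+$, contrary to Lemma 5.3. ∎

## 6. The Fatou set

Call a component of $\mathcal U$ *recurrent* if one of its orbits has a limit point in $\mathcal U$. Such a component is periodic, and (F4) applies to an iterate. By (F4) and equicontinuity, forward orbits of its compact subsets are relatively compact in $\mathcal U$.

On a non-recurrent component, all limits of the iterates take values in $K\setminus\mathcal U=J$. So $\operatorname{dist}(f^n(\cdot),J)\to0$ locally uniformly there.

### Periodic components

**Lemma 6.1.** *If $U$ is a non-recurrent component fixed by an iterate $F$ of $f$, then $F^n$ converges locally uniformly on $U$ to a semi-parabolic point.*

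*Proof.* Let $g=\lim F^{n_i}:U\to J$, and suppose $Dg(z)\ne0$. Replacing $z$ by an iterate and shifting the $n_i$, we may assume that the forward $f$-orbit of $z$ lies in $N$. By (7), $Dg(z)e_z$ is nonzero and horizontal. This contradicts Lemma 5.1.

So all limit maps are constant. Their values are fixed by $F$, because $F\circ g=g\circ F$. By (F2), each $\omega$-limit set under $F$ consists of finitely many fixed points, and is therefore a single point. Thus $F^n\to p\in J$ locally uniformly on $U$.

Let $\lambda$ and $\nu$ be the multipliers of $p$ along $E^c$ and $E^s$. We have $|\nu|<1\le|\lambda|$. If $|\lambda|>1$, then $U\subset W^s(p)\subset J^+$, which is absurd. Hence $|\lambda|=1$.

Choose coordinates $(s,t)$ at $p$ with $DF(p)=\operatorname{diag}(\lambda,\nu)$, in which the stable disc is $\{s=0\}$. On any compact subset of $U$ and for large $n$, write $F^n=(s_n,t_n)$. Since $\{s=0\}\subset J^+$, the function $s_n$ does not vanish. Also
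$$s_{n+1}=(\lambda+o(1))s_n,\qquad t_{n+1}=\nu t_n+o(|s_n|+|t_n|).$$
It follows that
$$t_n/s_n\to0\quad\text{locally uniformly on }U.\tag{9}$$

Suppose $\lambda$ is not a root of unity. We adapt Fatou's snail lemma. On a small coordinate ball about $p$, the map $F$ preserves the property that the difference of two points lies in the cone $\{|t|\le|s|\}$. Hence $s_n$ is injective on every straight disc in $U$ whose direction lies in this cone and whose orbit stays in that ball.

As $s_n$ omits $0$, Koebe's theorem bounds the derivative of $\log s_n$ along such a disc, at its centre. Using two independent directions near a late iterate of any given point, we see that $ds_n/s_n$ is locally uniformly bounded on $U$.

Fix $z_0\in U$. The functions $s_n/s_n(z_0)$ therefore form a normal family. Every limit $H$ satisfies $H(z_0)=1$ and $H\circ F=\lambda H$. So $H$ is nonconstant, and its open image contains the unit circle.

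Since $p\in J^*$, there are saddles converging to $p$. Their stable discs contain graphs $s=\varphi_j(t)$ over a fixed disc, with $\varphi_j\to0$ and $\varphi_j(0)\ne0$. Since $|s_{n+1}/s_n|\to1$, we can choose $n_j\to\infty$ with $|\varphi_j(0)/s_{n_j}(z_0)|\to1$. By (9), along a subsequence,
$$\frac{s_{n_j}-\varphi_j(t_{n_j})}{s_{n_j}(z_0)}\longrightarrow H-\omega,\qquad|\omega|=1.$$
The limit is nonconstant and has a zero. By Hurwitz's theorem, $F^{n_j}(U)$ meets a stable disc for large $j$. Stable discs lie in $J^+$, a contradiction. ∎

Call such components *parabolic*, and let $\mathcal P$ be their union.

Let $p$ be any semi-parabolic point, with $F$ and $(s,t)$ as in (F5). Then $p\in J$, since the derivatives of order $k+1$ of $F^n$ at $p$ are unbounded. The function $X=1/(ks^k)$ satisfies $X\circ F=X+1+O(|s|)$. This has two consequences.

**(P1)** *For each $\alpha>0$ there is $r>0$ such that*
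$$\{0<|s|<r,\ |\arg s^k|<\pi-\alpha,\ |t|<r\}\subset\mathcal P.$$
Indeed, orbits of these points stay near $p$ and converge to it. They eventually enter one of the $k$ forward invariant components of $\{\operatorname{Re}X>M,\ |t|<r\}$, with $M$ large. So their components in $\mathcal U$ are periodic and non-recurrent.

**(P2)** *On a parabolic component where $F^n\to p$, we have $kn\,s_n^k\to1$ and $t_n/s_n\to0$ locally uniformly.* This follows from the formula for $X\circ F$ and from (9).

By (P1) and (P2), for $z$ in a compact subset of such a component and $n$ large, $\mathcal P$ contains a ball about $F^nz$ of radius comparable to $|F^nz-p|$.

**Lemma 6.2.** *Let $Q'\subset\mathcal P$ be compact and put $P'=\bigcup_{n\ge0}f^nQ'$. If $y_i\in\mathcal U\setminus\mathcal P$ and $\kappa(y_i)\to0$, then $\operatorname{dist}(y_i,P')/\kappa(y_i)\to\infty$.*

*Proof.* Otherwise, along a subsequence, there are $w_i\in P'$ with $|y_i-w_i|\le C\kappa(y_i)$. Then $\kappa(w_i)\to0$, so the $w_i$ are later and later iterates of points of $Q'$. We may assume that they converge to a semi-parabolic point $p$.

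Since $y_i\notin\mathcal P$, the remark before the lemma gives $|w_i-p|\le C|y_i-w_i|$. Hence $|y_i-p|\le C\kappa(y_i)$.

The ball $B(y_i,\kappa(y_i))$ lies in the component of $y_i$, so it misses $\mathcal P$. In the coordinates $(s,t)$, rescale these balls by $1/|y_i-p|$. Along a subsequence they contain a common open set, and hence a common point with $s^k\notin(-\infty,0]$. This contradicts (P1). ∎

### Wandering components

**Proposition 6.3.** *Every component of $\mathcal U$ is periodic.*

*Proof.* Suppose the union $\mathcal W$ of the wandering components is nonempty. Enlarge $Q$ so that it meets $\mathcal W$. Since $Q$ meets only finitely many components, it splits into compact sets $Q_r$, $Q_p$ and $Q_w$, lying in recurrent, parabolic and wandering components respectively. Put
$$\delta_m=\min\{\kappa(f^kq):q\in Q_w,\ 0\le k\le m\}.$$
This sequence is positive and nonincreasing, and it tends to $0$.

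Let $\mathcal W_0$ be the set of $z\in\mathcal W$ with $G^-(z)<\eta$ whose component $U$ satisfies $f^n(U)\cap Q=\emptyset$ for all $n\ge0$. It is open, and every compact subset of $\mathcal W$ is eventually mapped into it. For $z\in\mathcal W_0$ put
$$\phi(z)=\inf\Big\{\liminf_{i\to\infty}\frac{\kappa(f^{m_i}z_i)}{\delta_{m_i}}\ :\ z_i\to z,\ m_i\to\infty\Big\}.$$
A diagonal argument shows that the infimum is attained. We prove three incompatible statements.

*(i) $\phi$ is finite somewhere.* For infinitely many $m_i$ we have $\delta_{m_i}<\delta_{m_i-1}$. Then $\delta_{m_i}=\kappa(f^{m_i}q_i)$ for some $q_i\in Q_w$. Choose $n_0$ with $f^{n_0}Q_w\subset\mathcal W_0$. Since $\delta_{m_i}\le\delta_{m_i-n_0}$, any limit point $z$ of $f^{n_0}q_i$ has $\phi(z)\le1$.

*(ii) $\phi\ge(1+4/a)^{-1}$ everywhere.* Let $z_i\to z\in\mathcal W_0$, $m_i\to\infty$ and $y_i=f^{m_i}z_i$. Then $\operatorname{dist}(y_i,J)\to0$. By Corollary 5.5, for large $i$ there is $w_i\in P_{m_i}$ with
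$$|w_i-y_i|\le(4/a)\,\kappa(y_i).$$
The set $\{G^+\ge g_0\}$ and the forward orbit of $Q_r$ are at positive distance from $J$. Lemma 6.2 excludes the forward orbit of $Q_p$. So $w_i\in\bigcup_{k=0}^{m_i}f^kQ_w$ for large $i$. Therefore
$$\delta_{m_i}\le\kappa(w_i)\le(1+4/a)\,\kappa(y_i).$$

*(iii) If $\phi(z)<\infty$, there is $z''\in\mathcal W_0$ with $\phi(z'')\le(1-a/4)\phi(z)$.* Let $U$ be the component of $z$. Choose $z_i\to z$ and $m_i\to\infty$ such that $y_i=f^{m_i}z_i$ satisfies $\kappa(y_i)/\delta_{m_i}\to\phi(z)$.

For large $i$, the ball $B(y_i,\kappa(y_i))$ lies in $f^{m_i}(U)$, which misses $P_{m_i}$ by the definition of $\mathcal W_0$. So the disc $\gamma_i$ of $(z_i,m_i,\kappa(y_i))$ is defined. Lemma 5.4 gives points $z_i'=\gamma_i(\xi_i)$, with $|\xi_i|\le1/2$, such that
$$\kappa(f^{m_i}z_i')\le(1-a/4)\,\kappa(y_i).$$
By Lemma 5.3, a subsequence of $(z'_i)$ converges to some $z'\in U$, with $|z'-z|\le\rho$. By (N3), $z''=f(z')$ belongs to $\mathcal W_0$. Using the points $f(z_i')$, the times $m_i-1$ and the inequality $\delta_{m_i-1}\ge\delta_{m_i}$, we obtain (iii).

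Statements (i) and (iii) give $\inf\phi=0$, contrary to (ii). ∎

## 7. Proof of (B) and (C)

Put $P_\infty=\bigcup_mP_m$. By §6, the compact set $Q$ lies in finitely many recurrent or parabolic components. Hence $\overline{P_\infty}\cap J$ is a finite subset of $T$.

**There are no rotation domains.** Let $\Sigma\subset U$ be as in (F4). Then $\Sigma\subset K\subset V$, and $\overline\Sigma\setminus\Sigma$ is a nonempty subset of $J$. This subset is infinite. Otherwise a polynomial vanishing on it, but not at some point of $\Sigma$, would violate the maximum principle on $\Sigma$.

Choose $x\in\overline\Sigma\setminus\Sigma$ outside $\overline{P_\infty}$. A point $z\in\Sigma$ close enough to $x$ satisfies
$$\operatorname{dist}(z,J)<\rho_1,\qquad\kappa(z)<\tfrac a4\min\{\rho_1,\operatorname{dist}(z,P_\infty)\}.$$
But $f^{m_i}z\to z$ for some $m_i\to\infty$. This contradicts Corollary 5.5.

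**There are finitely many components.** Every component is now known to be attracting or parabolic. It suffices to show that every cycle of components meets $Q$.

Suppose a cycle misses $Q$. Then it misses every $P_m$. Take $z\in V$ in this cycle, which is possible after forward iteration. Proposition 5.2(a) gives
$$\|Df^m(z)\|\ge\min\{\rho,\kappa(f^mz)\}\qquad(m\ge0).$$
In an attracting basin, the left side tends to $0$ and the right side is bounded below.

In a parabolic component, (P2) shows that $(s_n,t_n)/s_n(z)\to(1,0)$ uniformly near $z$. By Cauchy's estimate, $\|DF^n(z)\|=o(|s_n(z)|)$. But (P1) and (P2) give $\kappa(F^nz)\ge C^{-1}|s_n(z)|$.

Both cases are impossible, and (B) follows. By (P1), every semi-parabolic point attracts a component, so $T$ is finite.

**Expansion.** Let $\Lambda\subset J\setminus T$ be compact. We claim that there is $M$ such that
$$\|Df^m|E^c(z)\|\ge2\qquad\text{whenever }m\ge M\text{ and }f^mz\in\Lambda.\tag{10}$$
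Indeed, $R=\min\{\rho,\operatorname{dist}(\Lambda,P_\infty)\}$ is positive. Suppose $m_i\to\infty$ and $f^{m_i}z_i\in\Lambda$, and let $\gamma_i$ be the disc of $(z_i,m_i,R)$. All limits of the $\gamma_i$ are constant by Lemma 5.3, so $\gamma_i'(0)\to0$. By (8), $\|Df^{m_i}(z_i)\|\to\infty$. Together with (2), this proves (10).

If $T=\emptyset$, take $\Lambda=J$. Then $E^c$ is uniformly expanded and $f$ is hyperbolic. If $T\ne\emptyset$, then $f$ is not hyperbolic, since $T\subset J$.

Finally, let $\mu$ be an ergodic measure on $J$ not carried by $T$. Choose $\Lambda$ with $\mu(\Lambda)>0$. A typical orbit visits $\Lambda$ along a sequence of times of positive density whose gaps are at least $M$. By (10), the derivative along $E^c$ at least doubles across each gap. So the exponent of $\mu$ along $E^c$ is positive. This proves (C) and completes the proof of the Theorem. ∎
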